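\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wT}{\widetilde{T}}

\title[Disjointness of area-preserving surface flows]{Disjointness of
area-preserving surface flows from systems of probabilistic origin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is proved that every real-analytic area-preserving flow with a finite,
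nonempty set of fixed points on a closed orientable surface is disjoint from
all ergodic Gaussian flows, Poisson suspensions and infinitely divisible
processes. No Diophantine condition is assumed. The same holds for every smooth
area-preserving flow whose fixed points exist and are non-degenerate. The
aperiodic ergodic components of the latter flows, as well as Kochergin flows
over arbitrary irrational rotations, are shown to be joining prime. The proofs
rest on a dimension gap for joinings of special flows over interval exchange
transformations.
\end{abstract}

\maketitle

\section{Introduction}
Gaussian systems, Poisson suspensions and the systems generated by stationary
infinitely divisible (ID) processes are known as systems of probabilistic
origin. Motivated by the problem of finding smooth models for them,
Fr\k{a}czek and Lema\'nczyk \cite{Fr-Le1,Fr-Le2} set out to show that they are
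disjoint, in the sense of \cite{Fu}, from flows on surfaces. Their tool was the
ELF property: in a system of probabilistic origin every weak limit of
off-diagonal joinings is ergodic (see also \cite{DFLP}). In this way they
separated Gaussian flows from the ergodic surface flows with non-degenerate
saddles that have a suitable transversal. Brzykcy and Fr\k{a}czek \cite{Br-Fr}
applied the method to almost every interval exchange transformation (IET) with
a symmetric permutation of an odd number of letters.

The ELF property cannot settle the problem for surface flows in general.
Mixing flows are ELF, and an area-preserving flow may be mixing \cite{Ko}, even
when its saddles are non-degenerate \cite{Ch-Wr}. Spectral arguments cannot
settle it either, as the spectrum may be countable Lebesgue \cite{FFK}.

Another approach uses the fact that systems of probabilistic origin split into
independent pieces (see \cite{Ry-Th}). Following \cite{LPR}, an ergodic system
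on $X$ is \emph{joining prime} (JP) if each of its ergodic joinings $\lambda$
with a product of weakly mixing systems on $(Y_1,\nu_1)$ and $(Y_2,\nu_2)$
equals $\lambda_{X,Y_1}\otimes\nu_2$ or $\lambda_{X,Y_2}\otimes\nu_1$.

\begin{proposition}[\cite{LPR}]
A weakly mixing JP system is disjoint from every system generated by an ergodic
stationary ID process.
\end{proposition}

\noindent For surface flows with saddles, the main source of the JP property has
been Ratner's shearing property \cite{Ra} in its switchable form
\cite{Fa-Ka,Ka-Ku,KKU}. It shows that non-product ergodic joinings have finite
fibres, but it has been established only under Diophantine conditions. Few
results hold without such conditions. The closest to ours is the theorem of
Kanigowski, Okunev and Zelada \cite{KOZ}, who proved weak mixing for all flows
with analytic saddles. Kanigowski and Ravotti \cite{Ka-Ra} proved multiple
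mixing for all Kochergin flows with one fixed point.

In this paper we solve the disjointness problem for all flows with analytic or
non-degenerate saddles. Consider a $C^\infty$ area-preserving flow on a closed
connected orientable surface, with a finite nonempty set of fixed points.
Assume that near each saddle the Hamiltonian is real-analytic in some smooth
chart. We prove the following (see Theorem~\ref{main}).
\begin{itemize}
\item The flow is disjoint from every ergodic Gaussian flow, Poisson suspension
and stationary ID process. In particular, none of these is a factor of it.
\item If all saddles are non-degenerate, or more generally are given by
homogeneous polynomials of the same degree, then every aperiodic ergodic
component is JP. Its pairwise independent self-joinings are independent, and it
has no two independent nontrivial factors.
\end{itemize}
The genus, the saddle connections and the underlying IET are arbitrary.

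Both statements come from a gap in the possible size of a joining. Given a
joining of an aperiodic ergodic component with an arbitrary flow on $Y$, we
measure the dimension of its fibres over $Y$ transversally to the orbits. For
the product joining this dimension is $1$. For every other ergodic joining it
is less than $5/6$ (Theorem~\ref{gap}). It is less than $1/2$ for saddles of
the same degree, and it is $0$ for non-degenerate saddles (Theorem~\ref{hom}).
Codimensions coming from independent systems add up, so the flow can be
correlated with only boundedly many of them.

The idea behind the gap is as follows. As in Ratner's argument, two points of a
fibre cannot drift apart along the orbits by a small but definite amount.
Without Diophantine conditions we cannot produce such a drift for every close
pair. We show instead, by counting points on orbits, that it occurs at a
positive proportion of all distance scales. At those scales the fibre is
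porous, and a covering argument of the kind used for mean porous sets
\cite{Ko-Ro} bounds its dimension. No renormalization is used.

\section{Preliminaries}
\subsection{Joinings}
Our reference for joinings is \cite{Gl}. By Varadarajan's theorem \cite{Va},
every Borel flow on a standard Borel space has an equivariant Borel embedding
into a continuous flow on a compact metric space. Throughout,
$\mathcal S=\{S_t\}$ denotes a probability-preserving flow on $(Y,\nu)$, and we
assume that $Y$ is compact and $\mathcal S$ is continuous. We use the following
elementary fact.
\begin{equation}\label{onesided}
\parbox{0.85\textwidth}{A probability measure on $X\times Y$ invariant under a
flow $\{R_t\times Id\}$ is a product, provided that its marginal on $X$ is
ergodic for $\{R_t\}$.}
\end{equation}

Let $\{T_t\}$ be an ergodic flow on $X$. For $v\in\R^K$ put
$\mathcal T_v=T_{v_1}\times\dots\times T_{v_K}\times Id_Y$ and
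$|v|=\max_k|v_k|$. A joining $\lambda$ of $K$ copies of $\{T_t\}$ with
$\mathcal S$ will be called \emph{free} if there is no $v\neq0$ such that
$\mathcal T_{sv}\lambda=\lambda$ for all $s\in\R$. By \eqref{onesided}, for
$K=1$ every non-product joining is free.

\begin{lemma}\label{sep}
If $\lambda$ is ergodic and free, then there are $p>0$ and an invariant Borel
set $\Gamma\subset X^K\times Y$ of full measure such that
$\mathcal T_v\Gamma\cap\Gamma=\emptyset$ for $0<|v|\le p$.
\end{lemma}
\begin{proof}
Embed $X$ in a compact model and let $\Gamma$ be the set of $\lambda$-generic
points. The stabilizer of $\lambda$ in $\R^K$ is closed and contains no line,
so it is discrete. Points of $\mathcal T_v\Gamma$ are generic for
$\mathcal T_v\lambda$, which differs from $\lambda$ for small $v\ne0$.
\end{proof}

\subsection{Special flows}\label{special}
Let $T$ be an ergodic automorphism of $(X,\mu)$. For a function $h$ on $X$ we
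write $h^{(n)}$, $n\in\Z$, for its Birkhoff sums, so that $h^{(1)}=h$ and
$h^{(n+k)}=h^{(n)}+h^{(k)}\circ T^n$. Let $f$ be integrable with $\inf f>0$.
The special flow $T^f$ acts on $X^f=\{(x,s):0\le s<f(x)\}$ by
\[
T^f_t z=\big(T^nx,\ s+t-f^{(n)}(x)\big),\qquad z=(x,s),
\]
where $n=n(t,z)$ satisfies $f^{(n)}(x)\le s+t<f^{(n+1)}(x)$. It preserves the
normalized measure $\mu^f=d\mu\,ds/\int f\,d\mu$. The formula
$h[t](z)=h^{(n(t,z))}(x)$ defines an additive cocycle of $T^f$, and
\begin{equation}\label{L1}
\int|h[t]|\,d\mu^f\le |t|\int|h|\,d\mu\Big/\int f\,d\mu .
\end{equation}
Indeed, this is immediate for $|t|<\inf f$ and extends by additivity.

Put $\wT(x,y)=(Tx,S_{f(x)}y)$. The map $((x,y),s)\mapsto((x,s),S_sy)$
conjugates the special flow over $\wT$ under $f$ to $T^f\times\mathcal S$. Hence
every joining of $T^f$ and $\mathcal S$ is the image of $\PP^f$ for a
$\wT$-invariant probability measure $\PP$ on $X\times Y$ with marginal $\mu$.

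\subsection{Systems of probabilistic origin}\label{prob}
By a \emph{Gauss--Poisson} automorphism or flow we mean the product of an
ergodic Gaussian system and an ergodic Poisson suspension, either of which may
be trivial. Such systems are weakly mixing. Every ergodic stationary ID
sequence generates a factor of a Gauss--Poisson automorphism, and every ergodic
stochastically continuous stationary ID process is weakly mixing
\cite{Mar,Ro-Za,Roy}. We say that a flow is \emph{of probabilistic origin} if
it is a factor of a Gauss--Poisson flow or is generated by such a process.

\begin{lemma}\label{divide}
Suppose that an ergodic automorphism $R$ of $X$ is not disjoint from a
Gauss--Poisson automorphism $S$. Then for every $N$ there is an ergodic joining
of $R$ with a product of $N$ automorphisms in which none of the $N$ coordinates
is independent of $X$.
\end{lemma}
\begin{proof}
Write the Gaussian process as $N^{-1/2}$ times a sum of $N$ independent copies.
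Write the Poisson process as a superposition of $N$ independent ones, with
intensity divided by $N$. This makes $S$ a factor of a product on
$Y_1\times\dots\times Y_N$. The relatively independent self-joining of this
product over $S$ is a product of $2N-1$ copies of the Gaussian system and $N^2$
Poisson suspensions with intensity divided by $N^2$. It is ergodic, so the
extension is relatively weakly mixing.

Take a non-product ergodic joining of $R$ and $S$. Its relatively independent
extension to $X\times Y_1\times\dots\times Y_N$ is then ergodic
\cite[Chapter~9]{Gl}. Choose $\varphi\in L^2(X)$ of mean zero with
$h=\E(\varphi|Y)\ne0$, and let $h=\sum_k h_k$ be the decomposition by total
order of Wiener--It\^o chaos. Then
\[
\|\E(\varphi|Y_i)\|^2=\|\E(h|Y_i)\|^2=\sum_kN^{-k}\|h_k\|^2>0 .\qedhere
\]
\end{proof}

\section{Interval exchange transformations}
\subsection{Singular roof functions}\label{setting}
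Let $\T=\R/\Z$, let $\Sigma\subset\T$ be finite and nonempty, and put
$u(x)=\dist(x,\Sigma)$. Let $T$ be a bijection of $\T$ which is a rotation on
each component of $\T\setminus\Sigma$. We denote by $X$ the set of points whose
orbits avoid $\Sigma$, and we assume that $X$ contains no periodic point. Let
$\mu$ be an ergodic measure which is the normalized restriction of Lebesgue
measure to an invariant set of positive measure.

We write $A\asymp B$ if $A/B$ lies between two positive constants. The letters
$c,C$ stand for positive constants depending only on $T,\Sigma,\mu,f$.

\begin{definition}\label{roof}
A $C^2$ function $f:\T\setminus\Sigma\to\R$ with $\inf f>0$ is a
\emph{singular roof} if on each side of each $\sigma\in\Sigma$
\[
f''(\sigma\pm h)\asymp h^{-2-\gamma}|\log h|^{\kappa}\quad\text{as }h\to0^+,
\]
where either $\gamma=\kappa=0$ (a logarithmic singularity), or $0<\gamma<1$ and
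$\kappa\in\R$. The pair $(\gamma,\kappa)$ may depend on the point and on the
side. If it does not, $f$ is called \emph{homogeneous}.
\end{definition}

Until the end of Section~\ref{secdis}, $f$ is a singular roof and $\gamma$ is
the largest of its exponents. Put $g=u^{-2}+|f''|$. Then
\begin{equation}\label{g}
\begin{gathered}
g\ge u^{-2}\ge4,\qquad cg-C\le f''\le g,\qquad |f'|\le Cug,\\
g(x')\asymp g(x)\quad\text{if }|x'-x|\le u(x)/2 .
\end{gathered}
\end{equation}

\begin{notation}
For $n\in\Z$ let
\[
F_n=f^{(n)},\quad a_n=(f')^{(n)},\quad b_n=g^{(n)},\quad U_n=(ug)^{(n)},\quad
D_n=\max\big(|a_n|,|b_n|^{1/2}\big).
\]
\end{notation}
Roughly, $1/D_n(x)$ is the distance from $x$ at which the drift after $n$ steps
has size one. Note that $D_{-n}(T^nx)=D_n(x)$. We have $g\le(ug)^2$, and
$(ug)^s$ is integrable for $0<s<1/(1+\gamma)$. Since $t\mapsto t^s$ is
subadditive,
\begin{equation}\label{moment}
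2|n|^{1/2}\le D_n\le C|U_n|,\qquad
\int|U_n|^s\,d\mu\le C_s|n|\quad\text{for }0<s<\frac1{1+\gamma}.
\end{equation}

\subsection{Birkhoff sums}
An \emph{$n$-strip} is a component of
$\T\setminus\bigcup_{0\le j<n}T^{-j}\Sigma$. The maximal length of an $n$-strip
tends to zero. Otherwise all forward images of some short open arc $J$ avoid
$\Sigma$. Choose $q\ge1$ with $T^qJ\cap J\neq\emptyset$. Then
$T^{iq}J=J+i\zeta$ for all $i\ge0$, where $|\zeta|<|J|$. If $\zeta\ne0$ these
arcs cover $\T$, and if $\zeta=0$ the points of $J$ are periodic. Both are
impossible.

\begin{lemma}\label{count}
Let $\Delta$ be an $n$-strip of length $w$, and let $N(h)$ be the number of
$0\le j<n$ with $\dist(T^j\Delta,\Sigma)\le h$. Then
$N(h)\le8\,\#\Sigma\,(h/w)N(w)$ for all $h\ge w$.
\end{lemma}
\begin{proof}
Let $M$ be the largest number of arcs $T^j\Delta$, $0\le j<n$, with a common
point. At least half of the corresponding indices lie in the same half of
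$[0,n-1]$. Subtracting the smallest of them, we obtain at least $M/2$ integers
$k\in[0,(n-1)/2]$ with $T^k\Delta\cap\Delta\neq\emptyset$.

Some arc $T^{j_0}\Delta$, $0\le j_0<n$, has an endpoint in $\Sigma$. For one
choice of sign all the numbers $j_0\pm k$ lie in $[0,n-1]$, and the arcs
$T^{j_0\pm k}\Delta$ meet $T^{j_0}\Delta$. Hence $N(w)\ge M/2$. The arcs
counted by $N(h)$ lie in the $2h$-neighbourhood of $\Sigma$, so
$wN(h)\le4\,\#\Sigma\,hM$.
\end{proof}

Taking $h=1$, we see that on an $n$-strip of length $w$
\begin{equation}\label{bn}
b_n\ge N(w)/(4w^2)\ge cn/w .
\end{equation}
Thus $b_n/n\to\infty$ uniformly. By \eqref{g} and the identity
$F_{-n}=-F_n\circ T^{-n}$, there is $n_0\ge1$ such that
\begin{equation}\label{convex}
c|b_n|\le\operatorname{sgn}(n)F_n''\le|b_n|\quad\text{for }|n|\ge n_0 .
\end{equation}

\begin{lemma}\label{local}
There is $C_1\ge2$ with the following property. Let $x\in X$, $n\ne0$,
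$D=D_n(x)$ and $J=\{x':|x'-x|\le1/(2D)\}$. For $x'\in J$ we have
$T^nx'-T^nx=x'-x$ and
\[
D_n(x')\le C_1D,\qquad|F_n(x')-F_n(x)|\le C_1D|x'-x| .
\]
If $|n|\ge n_0$ and $0<\eta\le1$, then $\{x'\in J:|F_n(x')-F_n(x)|\le\eta\}$ is
a union of at most two arcs of length at most $C_1\sqrt\eta/D$.
\end{lemma}
\begin{proof}
Put $b=|b_n(x)|$. Every point $T^jx$ appearing in the sum $F_n(x)$ satisfies
$u(T^jx)\ge b^{-1/2}\ge1/D$. Hence the corresponding iterates move $J$ rigidly,
and $|b_n|\asymp b$ on $J$ by \eqref{g}. It follows that
$|a_n-a_n(x)|\le Cb/D\le Cb^{1/2}$ on $J$. This gives the first assertions.

By \eqref{convex}, $F_n$ is convex or concave on $J$, so the last set has at
most two components. Let $\ell>0$ be the length of one of them. On it $F_n$
oscillates by at most $2\eta$. Therefore $b\ell^2\le C\eta$, and
$|a_n|\le2\eta/\ell$ at one of its points. Thus
$\ell|a_n(x)|\le2\eta+C\ell b^{1/2}\le C\sqrt\eta$, and so
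$\ell D\le C\sqrt\eta$.
\end{proof}

\begin{lemma}\label{size}
Let $f$ be homogeneous. Put $V_n=n+|a_n|$ if $\gamma=0$ and $V_n=U_n$ if
$\gamma>0$. Then the family $\log(D_n/V_n)$, $n\ge n_0$, is bounded in
probability with respect to $\mu$.
\end{lemma}
\begin{proof}
It suffices to argue with Lebesgue measure. Let $\gamma=0$. By \eqref{bn} and
\eqref{convex}, the set $\{|a_n|\le\vep n\}$ occupies a proportion at most
$C\vep$ of each $n$-strip. Outside a set of measure $C\vep$ we have
$u(T^jx)\ge\vep/n$ for $0\le j<n$. As $g\le Cu^{-2}$, the integral of $b_n$
over these points is at most $Cn^2/\vep$. So $b_n\le n^2/\vep^2$ outside a set
of measure $C\vep$, which proves the claim.

Let $\gamma>0$ and $\psi(h)=h^{-1-\gamma}(\log(2/h))^\kappa$. Then
$ug\asymp\psi(u)$, and $\psi(h')\le C(h/h')^{1+\gamma/2}\psi(h)$ for
$h\le h'\le1$. Let $\Delta$ be an $n$-strip of length $w$. If $x\in\Delta$ is
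at distance at least $\vep w$ from the endpoints, Lemma~\ref{count} gives
\[
U_n(x)\le CN(w)\psi(\vep w)+C\sum_{l\ge0}N(2^{l+1}w)2^{-l(1+\gamma/2)}\psi(w)
\le C_\vep N(w)\psi(w).
\]
On the other hand $F_n''\ge cN(w)\psi(w)/w$ on $\Delta$. Hence
$|a_n|\ge\vep N(w)\psi(w)$ outside a subset of $\Delta$ of length $C\vep w$.
Together with $D_n\le CU_n$, this completes the proof.
\end{proof}

\section{Dimension of joinings}
\subsection{Transversal dimension}
Let $\lambda$ be a probability measure on $(X^f)^K\times Y$. The \emph{base
point} of $\omega=((x_1,s_1),\dots,(x_K,s_K),y)$ is $(x_1,\dots,x_K)\in\T^K$.
Take the dyadic cube of side $2^{-L}$ containing it, and let $q_L(\omega)$ be
the conditional probability, given $y$, that the base point lies in this cube.

\begin{definition}
The \emph{transversal dimension} $\dim(\lambda|Y)$ is the infimum of all
$\theta$ such that $\lambda\{q_L\le2^{-\theta L}\}\to0$ as $L\to\infty$.
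\end{definition}

\begin{remark}\label{cover}
Suppose that for every $\vep>0$ and all large $L$ there is a Borel set $E$ with
$\lambda(E)>1-\vep$ such that, for each $y$, the base points of the fibre $E_y$
meet at most $2^{(\theta+\vep)L}$ dyadic cubes of side $2^{-L}$. Then
$\lambda\{q_L\le2^{-\theta'L}\}\le\vep+2^{(\theta+\vep-\theta')L}$, so
$\dim(\lambda|Y)\le\theta$. For each $\vep$ it is enough to treat a sequence of
$L$ with bounded gaps.

On the other hand, if in a joining one copy of $X^f$ is independent of $Y$,
then $\dim(\lambda|Y)\ge1$ by the Lebesgue differentiation theorem.
\end{remark}

\subsection{Arbitrary singularities}
Put
\[
\theta_\gamma=1-\frac1{3(1+\gamma)}<\frac56 .
\]
Let $\wT$ be an automorphism of a standard probability space $(\Omega,\PP)$
with a factor map $\omega\mapsto x(\omega)$ onto $(X,\mu,T)$. Fix
$G\subset\Omega$ and positive numbers $\eta<p$ and $r$. We call
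$Z\subset\Omega$ \emph{synchronous} if
\[
|F_n(x)-F_n(x')|\notin[\eta,p]
\]
whenever $n\in\Z$ and $\omega,\omega'\in Z$, with $x=x(\omega)$ and
$x'=x(\omega')$, satisfy
\[
\wT^n\omega,\ \wT^n\omega'\in G,\qquad|x-x'|<r,\qquad|T^nx-T^nx'|<r .
\]

\begin{proposition}\label{porous}
For all $p,\vep>0$ there are $\eta\in(0,p)$ and $\delta\in(0,\vep)$ with the
following property. If $\PP(G)>1-\delta$ and $r>0$, then for all large $L$
there is a set $E$ with $\PP(E)>1-\vep$ such that, for every synchronous
$Z\subset E$, the set $x(Z)$ meets at most $2^{(\theta_\gamma+\vep)L}$ dyadic
arcs of length $2^{-L}$.
\end{proposition}
\begin{proof}
Let $m$ be a large integer depending on $p$ and $\vep$, with
$Q=2^m>C_1\max(1,1/p)$. Let $I=\lceil L/m\rceil$, and choose $\eta<p$ with
$C_1\sqrt\eta<Q^{-3}$. Define
\[
B_i(x)=\{n\in\Z:D_n(x)\le Q^i\},\qquad\beta_i(x)=\#B_i(x).
\]
By \eqref{moment} these sets are finite and $B_0=\{0\}$.

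\emph{Step 1.} For every measurable $h\ge0$ and $l\ge0$,
\begin{equation}\label{transport}
\int\frac1{\beta_i(x)}\sum_{n\in B_{i+l}(x)}h(\wT^n\omega)\,d\PP
\le4Q^{3l}\int h\,d\PP .
\end{equation}
Indeed, $n\in B_{i+l}(x)$ if and only if $-n\in B_{i+l}(T^nx)$. By invariance
of $\PP$, the left side equals
$\int h(\omega)\sum_{n\in B_{i+l}(x)}\beta_i(T^nx)^{-1}d\PP$. The points
$(a_n(x),b_n(x))$ with $n\in B_{i+l}(x)$ are covered by $4Q^{3l}$ rectangles of
size $Q^i\times Q^{2i}$. If $n,n'$ correspond to the same rectangle, then
$n'-n\in B_i(T^nx)$. So each rectangle contributes at most $1$ to the sum.

\emph{Step 2.} Call $i\in\{2,\dots,I-1\}$ \emph{marked} for $\omega$ if
\begin{itemize}
\item[(a)] $\beta_{i-1}(x)\ge2\beta_{i-2}(x)$;
\item[(b)] fewer than $\beta_{i-2}(x)/3$ integers $n\in B_i(x)$ satisfy
$\wT^n\omega\notin G$;
\item[(c)] $Q^{-i}<r$, and $B_{i-2}(x)$ contains all $n$ with $|n|\le n_0$.
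\end{itemize}
Let $E$ be the set of points with at least $(1-\theta_\gamma-\vep/2)I$ marked
indices. We show that $\PP(E)>1-\vep$.

Choose $0<s<1/(1+\gamma)$ with $s/3>1-\theta_\gamma-\vep/8$. Apply
\eqref{moment} with a slightly larger exponent. With probability tending to
$1$, the set $B_{I-2}$ contains all $|n|\le Q^{s(I-2)}$, and then
\[
\sum_{i=2}^{I-1}\log_2\frac{\beta_{i-1}}{\beta_{i-2}}=\log_2\beta_{I-2}
\ge sm(I-2).
\]
A term of this sum is less than $1$ if (a) fails, and it is always at most
$3m+Q^{-3}\beta_{i-1}/\beta_{i-2}$. By \eqref{transport}, the expectation of
$Q^{-3}\beta_{i-1}/\beta_{i-2}$ is at most $4$. Hence, with probability at
least $1-\vep/4-o(1)$, the number $I_a$ of indices satisfying (a) obeys
\[
sm(I-2)\le I+3mI_a+16I/\vep .
\]
For large $m$ and $I$ this gives $I_a\ge(1-\theta_\gamma-\vep/4)I$.

By \eqref{transport} with $l=2$, condition (b) fails for a given $i$ with
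probability at most $12Q^6\delta$. Choose $\delta$ so small that, with
probability at least $1-\vep/4$, it fails for at most $\vep I/8$ indices. For
each $x$, condition (c) fails for only finitely many $i$. This proves the
claim.

\emph{Step 3.} Let $Z\subset E$ be synchronous. Suppose that $i$ is marked for
$\omega_1,\omega_2,\omega_3\in Z$, and that their images $x_1,x_2,x_3$ lie in
an arc of length $Q^{-i}$. Number them so that $\beta_{i-2}$ is largest at
$x_1$. By (a), the set $B_{i-1}(x_1)\setminus B_{i-2}(x_1)$ has at least
$\beta_{i-2}(x_1)$ elements. By Lemma~\ref{local} it is contained in each
$B_i(x_k)$. So by (b) it contains an $n$ with $\wT^n\omega_k\in G$ for
$k=1,2,3$, and $|n|>n_0$ by (c).

Lemma~\ref{local} gives $|F_n(x_k)-F_n(x_1)|\le C_1/Q<p$. Since $Z$ is
synchronous, these differences are less than $\eta$. By the same lemma, two of
the three points are at distance at most $C_1\sqrt\eta\,Q^{2-i}<Q^{-i-1}$.

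Split $Z$ into at most $2^I$ classes according to the set of marked indices. If
$i$ is marked, a class meets at most four dyadic arcs of length $Q^{-i-1}$
inside each dyadic arc of length $Q^{-i}$, because five would give three points
at mutual distances at least $Q^{-i-1}$. For other $i$ it meets at most $Q$ of
them. Hence $x(Z)$ meets at most $8^IQ^{(\theta_\gamma+\vep/2)I}$ dyadic arcs
of length $Q^{-I}$. This is at most $2^{(\theta_\gamma+\vep)L}$ if $m$, and
then $L$, are large.
\end{proof}

Weak mixing in the next theorem is essentially due to \cite{KOZ}. We include
the short proof that Proposition~\ref{porous} provides.

\begin{theorem}\label{gap}
The flow $T^f$ is weakly mixing. Every ergodic joining $\lambda$ of $T^f$ with
a flow $\mathcal S$ either is the product measure or satisfies
$\dim(\lambda|Y)\le\theta_\gamma<5/6$.
\end{theorem}
\begin{proof}
An eigenvalue $\tau\ne0$ gives a measurable $\varphi$ with $|\varphi|=1$ and
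$\varphi\circ T=e^{i\tau f}\varphi$ on an invariant set of full measure. Apply
Proposition~\ref{porous} to $\wT=T$, $p=1/|\tau|$ and $\vep=1/6$. Let $G$ be a
compact subset of this invariant set on which $\varphi$ is continuous, with
$\mu(G)>1-\delta$. If $r$ is small then $G$ is synchronous. So $E\cap G$, which
has measure at least $2/3$, is covered by arcs of total length tending to zero.
This is a contradiction.

Now let $\lambda$ be ergodic and not the product. Take $\wT$ and $\PP$ from
Subsection~\ref{special}. Take $\Gamma$ from Lemma~\ref{sep}, and write $2p$ for
the constant given there. Given $\vep$, take $\eta$ and $\delta$ from
Proposition~\ref{porous}. Since $\Gamma$ is invariant, there is a compact
$G\subset\{(x,y):((x,0),y)\in\Gamma\}$ with $\PP(G)>1-\delta$.

There is $r>0$ such that $G$ contains no pair $(x,y)$, $(x',S_vy)$ with
$|x-x'|<r$ and $\eta/2\le|v|\le2p$. Otherwise compactness gives such a pair
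with $x=x'$. Then $\Gamma$ contains both $((x,0),y)$ and $(T^f_{-v}(x,0),y)$,
which is impossible.

Let $E$ be the set given by the proposition, and put
\[
\widehat E=\{((x,s),S_sy):(x,y)\in E,\ 0\le s<\min(f(x),1/\vep)\}.
\]
Since $f$ is integrable, $\lambda(\widehat E)\to1$ as $\vep\to0$, uniformly in
$L$. Fix $y$ and consider the points $(x,s)\in\widehat E_y$ with $s$ in a given
interval of length $\eta/2$. The corresponding points $(x,S_{-s}y)\in E$ form a
synchronous set. Indeed, after $n$ steps the second coordinates of two of them
differ by $S_v$ with $v=F_n(x')-F_n(x)+s-s'$. So the base points of
$\widehat E_y$ meet at most
$\lceil2/(\vep\eta)\rceil2^{(\theta_\gamma+\vep)L}$ arcs, and
Remark~\ref{cover} applies.
\end{proof}

\subsection{Homogeneous singularities}
For a homogeneous roof we can use times that do not depend on the point. This
improves the bound, and it lets us treat several copies of the flow at once.
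For $t>0$ and $z=(x,s)$ put
\[
D(t,z)=\max\big(D_{n(t,z)}(x),\,D_{n(-t,z)}(x)\big).
\]
Looking in both time directions is the idea behind the switchable Ratner
property of \cite{Fa-Ka}. The next lemma says that a large part of the growth
of $\log D(t,z)$ takes place in steps of bounded size.

\begin{lemma}\label{scales}
Let $f$ be homogeneous, $K\ge1$ and $0<\vep<1$. There are $\delta>0$ and an
integer $M$ such that the following holds for every large integer $m$ and all
$I\ge I(m)$. Put $L=mI$ and $L'=\lceil(1+\gamma+\vep)L\rceil$. There are times
$t_i>0$ and measurable integer-valued functions $\rho_i\ge im$ on $X^f$,
$0\le i\le I$, with increments $d_i=\rho_{i+1}-\rho_i$, such that outside a set
of measure $\vep$:
\begin{itemize}
\item[(i)] $\rho_0+\sum_{i<I}|d_i|\le ML$;
\item[(ii)] $|\log_2D(t_i,z)-\rho_i|\le m$ and $|n(\pm t_i,z)|\ge n_0$ for all
but $\delta I$ indices $i<I$;
\item[(iii)] for every $\mathcal J\subset\{0,\dots,I-1\}$ with
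$\#\mathcal J\le(K+2)\delta I$,
\[
\rho_0+\sum_{i\in\mathcal J}d_i^++\sum_{i\notin\mathcal J}(d_i-Mm)^+
+(L'-\rho_I)^+\le(\gamma+4\vep)L .
\]
\end{itemize}
\end{lemma}
\begin{proof}
Define
\[
V(t,\cdot)=\begin{cases}
t+\max(|f'[t]|,|f'[-t]|)&\text{if }\gamma=0,\\
t+(ug)[t]+|(ug)[-t]|&\text{if }\gamma>0.\end{cases}
\]
We first show that
\begin{equation}\label{DV}
\lim_{m\to\infty}\limsup_{t\to\infty}\int_1^2
\mu^f\Big\{\Big|\log_2\frac{D(\alpha t,\cdot)}{V(\alpha t,\cdot)}\Big|>m-2\Big\}
\,d\alpha=0 .
\end{equation}
Let $W_n=\{|\log_2(D_n/V_n)|>m/2\}$. For $t\ge1$, the set of $\alpha\in[1,2]$
for which $n=n(\alpha t,z)\ge n_0$ and $x\in W_n$ has length at most
\[
\min\Big(1,\ \frac1t\sum_{n_0\le n\le Ct}1_{W_n}(x)f(T^nx)\Big).
\]
By Lemma~\ref{size} and the integrability of $f$, this tends to zero in
$\mu$-probability as $m\to\infty$, uniformly in $t$. The same then holds for
$\mu^f$. The quantities at time $-\alpha t$ and the point $z$ equal, up to
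sign, those at time $\alpha t$ and the point $T^f_{-\alpha t}z$, so they obey
the same estimate. Since $n(t,z)/t\to1/\int f\,d\mu$ almost everywhere and
$U_n\ge n$, we obtain \eqref{DV}.

We take $t_i=\alpha2^{im}$. Below we define $\rho_i$ so that, with probability
tending to $1$, $|\rho_i-\log_2V(t_i,\cdot)|\le2$ for all $i$. We then prove (i)
and (iii) outside a set of measure $\vep/2$, with $\delta$ and $M$ independent
of $m$ and of $\alpha\in[1,2]$. By \eqref{DV}, Fubini's theorem and Markov's
inequality, $\alpha$ can afterwards be chosen so that (ii) holds outside a set
of measure $\vep/2$.

\emph{The case $\gamma>0$.} Let $\rho_i=\lceil\log_2V(t_i,\cdot)\rceil$ and
$M=4$. Then $d_i\ge0$, and by \eqref{moment} we have $\rho_I\le L'$ with
probability tending to $1$. On this event (i) holds, and the left side of (iii)
equals
\begin{equation}\label{gain}
L'-\sum_{i\notin\mathcal J}\min(d_i,Mm).
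\end{equation}
The sequence $\xi_l=V(t_i,T^f_{2lt_i}z)$ is positive and stationary. With
$N=2^{m-1}$, additivity gives $V(t_{i+1},z)\ge\sum_{|l|<N}\xi_l$. Therefore
\[
\E\frac{V(t_i,\cdot)}{V(t_{i+1},\cdot)}
\le\frac1N\sum_{k=0}^{N-1}\E\frac{\xi_k}{\sum_{|l-k|<N}\xi_l}
\le\frac1N\sum_{k=0}^{N-1}\E\frac{\xi_k}{\xi_0+\dots+\xi_{N-1}}=\frac1N .
\]
So $\mu^f\{d_i<(1-\vep)m\}\le2^{2-\vep m}$. For large $m$, outside a set of
measure $\vep/4$, we have $d_i\ge(1-\vep)m$ for all but $\vep I/2$ indices. If
$(K+2)\delta\le\vep/2$, then \eqref{gain} is at most
$L'-(1-\vep)^2L\le(\gamma+4\vep)L$.

\emph{The case $\gamma=0$.} Let $h=f'1_{\{u\ge4^{-L}\}}$. Then
$\int|h|\,d\mu\le CL$. With probability tending to $1$ we have $h[t]=f'[t]$ for
all $|t|\le2^{L+1}$. For $0\le j\le L$ put
\[
A_j^\pm=2^{-j}h[\pm\alpha2^j],\qquad
\tau_j=j+\max_\pm\log_2(1+|A_j^\pm|),\qquad\rho_i=\lceil\tau_{im}\rceil .
\]
By \eqref{L1}, $\E|A_0^\pm|\le CL$, so $\E\rho_0=O(\log L)$.

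To control the upward jumps of $\tau_j$ we use the even convex $C^1$ function
$\chi(a)=(\sqrt{1+|a|}-1)^2\le|a|$. Let
$\Psi(a,b)=\chi(a)-\chi(b)-\chi'(b)(a-b)\ge0$. If $1+|b|=2^k(1+|a|)$ with a
real $k\ge0$, then
\begin{equation}\label{bregman}
\Psi(a,b)\ge\Psi(|a|,|b|)=\sqrt{1+|a|}\,\big(2^{k/4}-2^{-k/4}\big)^2\ge k^2/9 .
\end{equation}
Fix a sign and omit it. The variable $A_{j+1}$ is the mean of $A_j$ and a time
shift $A_j'$ of $A_j$. Hence
\[
\E\Psi(A_j,A_{j+1})\le\E\big(\Psi(A_j,A_{j+1})+\Psi(A_j',A_{j+1})\big)
=2\big(\E\chi(A_j)-\E\chi(A_{j+1})\big).
\]
The right sides sum to at most $2\E|A_0|\le CL$. By \eqref{bregman}, applied
for both signs,
\[
\sum_{j<L}\E\big((\tau_{j+1}-\tau_j)^+\big)^2\le CL .
\]
The Cauchy--Schwarz inequality now gives $\E\sum_i(d_i^+)^2\le Cm^2I$. So,
outside a set of measure $\vep/2$, we have $\rho_0\le\vep L/2$ and
$\sum_i(d_i^+)^2\le C'm^2I$, where $C'=4C/\vep$. There
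\begin{gather*}
\sum_i|d_i|\le\rho_0+2\sum_id_i^+\le(1+2\sqrt{C'})L,\\
\sum_{i\in\mathcal J}d_i^+\le\sqrt{(K+2)\delta C'}\,L,\qquad
\sum_i(d_i-Mm)^+\le C'L/M .
\end{gather*}
Also $(L'-\rho_I)^+\le\vep L+1$. Thus (i) and (iii) hold if $M$ is large and
$\delta$ is small.
\end{proof}

\begin{theorem}\label{hom}
Let $f$ be homogeneous. If $\lambda$ is a free ergodic joining of $K$ copies of
$T^f$ with a flow $\mathcal S$, then
\[
\dim(\lambda|Y)\le\frac{K\gamma}{1+\gamma}<\frac K2 .
\]
In particular, for logarithmic singularities this dimension is zero.
\end{theorem}
\begin{proof}
Take $\Gamma,p$ from Lemma~\ref{sep}. Fix $\vep$ and take $\delta,M$ from
Lemma~\ref{scales}. Choose $G\subset\Gamma$, compact in
$(\T\times\R)^K\times Y$, with $\lambda(G)>1-\vep\delta/2$ and with
$0<s_k<f(x_k)$ on $G$ for all $k$. Decrease $p$ so that these inequalities
persist when $x_k$ and $s_k$ are moved by at most $p$. Let $m$ be large, with
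$C_12^{-m}\le p/2$. Choose $0<\eta\le p/2$ with
$C_1\sqrt{2\eta}\le2^{-(M+3)m}$.

By compactness and Lemma~\ref{sep}, there is $0<r<p$ such that no two points of
$G$ with the same $y$ satisfy
\begin{equation}\label{forbid}
\max_k|x_k-x_k'|<r\quad\text{and}\quad\eta\le\max_k|s_k-s_k'|\le p .
\end{equation}

Write $\omega=(z_1,\dots,z_K,y)$, and let $\omega(t)$ be its image at time $t$.
Let $E$ be the set of $\omega$ such that each $z_k$ satisfies (i)--(iii) and has
height $s_k\le L$, and such that $\omega(t_i),\omega(-t_i)\in G$ for all but
$\delta I$ indices. Then $\lambda(E)>1-(K+2)\vep$ for large $I$. Let
$\mathcal J(\omega)$ consist of the indices $i<I$ which are exceptional in the
last condition, or in (ii) for some $z_k$, or satisfy $2^{-im}\ge r$. For large
$I$ we have $\#\mathcal J\le(K+2)\delta I$ on $E$.

Partition $E$ into classes by fixing $\mathcal J$, all the numbers
$\rho_i^k=\rho_i(z_k)$, and all $\lfloor s_k/\eta\rfloor$. By (i), each sequence
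$(\rho^k_i)_i$ has at most $(2e(Mm+1))^{I+1}$ possible values. So there are at
most $2^{\vep L}$ classes if $m$, and then $I$, are large.

Let $Z$ be the fibre of one class over a point $y$. An \emph{$i$-box} is a
product of dyadic arcs of lengths $2^{-\rho_i^k-2m}$, $1\le k\le K$. Let $N_i$
be the number of $i$-boxes containing base points of $Z$, and let
$d_i^k=\rho^k_{i+1}-\rho^k_i$. Trivially
$N_{i+1}\le N_i\prod_k2^{(d_i^k)^+}$. We claim that
\begin{equation}\label{step}
N_{i+1}\le4^KN_i\prod_k2^{(d_i^k-Mm)^+}\quad\text{for }i\notin\mathcal J .
\end{equation}
Fix $\omega\in Z$, and let $\omega'\in Z$ have its base point in the same
$i$-box. By (ii), $|x_k'-x_k|\le2^{-m}/D(t_i,z_k)$. Let $t=\pm t_i$ and
$n_k=n(t,z_k)$, and write the $k$th coordinate of $\omega(t)$ as
$(T^{n_k}x_k,h_k)$. Put
\[
v_k=s_k'-s_k-\big(F_{n_k}(x_k')-F_{n_k}(x_k)\big).
\]
By Lemma~\ref{local}, $|v_k|\le p$ and $|T^{n_k}x_k'-T^{n_k}x_k|<r$. Hence the
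$k$th coordinate of $\omega'(t)$ is $(T^{n_k}x_k',h_k+v_k)$. Both $\omega(t)$
and $\omega'(t)$ lie in $G$, so \eqref{forbid} forces $|v_k|<\eta$ for all $k$.
Thus $|F_{n_k}(x_k')-F_{n_k}(x_k)|<2\eta$ for all $k$ and for both signs.

For each $k$ use a sign for which
$D_{n_k}(x_k)=D(t_i,z_k)\ge2^{\rho_i^k-m}$. By Lemma~\ref{local}, $x_k'$ lies
in one of two arcs, depending only on $\omega$, of length at most
\[
C_1\sqrt{2\eta}\,2^{m-\rho_i^k}\le2^{d_i^k-Mm}\,2^{-\rho_{i+1}^k-2m}.
\]
This proves \eqref{step}.

We have $N_0\le\prod_k2^{\rho_0^k+2m}$, and each $I$-box meets at most
$\prod_k2^{(L'-\rho_I^k)^+}$ dyadic cubes of side $2^{-L'}$. Multiply all these
bounds and use (iii). The base points of $E_y$ meet at most
\[
2^{\vep L}\,2^{2mK}4^{KI}\,2^{K(\gamma+4\vep)L}\le2^{(K\gamma+(4K+2)\vep)L}
\]
such cubes, if $m$ and then $I$ are large. Since $L\le L'/(1+\gamma)$, the
theorem follows from Remark~\ref{cover}.
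\end{proof}

\section{Disjointness theorems}\label{secdis}
\begin{lemma}\label{add}
Let $x$ be a random point of $\T$ with absolutely continuous law, and let
$y_1,\dots,y_N$ be independent random variables on the same space. Let $q_L^i$
be the conditional probability, given $y_i$, of the dyadic arc of length
$2^{-L}$ containing $x$. If $N(1-\theta)>1$, then the probability that
$q_L^i>2^{-\theta L}$ for all $i$ tends to zero.
\end{lemma}
\begin{proof}
Given $\vep$, there is $H$ such that for every $L$ the dyadic arcs $\Delta$
with $\PP(x\in\Delta)>H2^{-L}$ have total probability less than $\vep$. For any
other arc, Markov's inequality and independence give
\[
\PP\big\{\PP(x\in\Delta|y_i)>2^{-\theta L}\text{ for all }i\big\}
\le\big(H2^{-(1-\theta)L}\big)^N .
\]
The sum of these bounds over at most $2^L$ arcs tends to zero.
\end{proof}

\begin{theorem}\label{six}
Let $N\ge6$, or let $N\ge2$ and $f$ be homogeneous. In every ergodic joining
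$\lambda$ of $T^f$ with a product of $N$ flows on $Y_1,\dots,Y_N$, at least one
$Y_i$ is independent of $X^f$. The same holds for joinings of an automorphism
$T^f_\tau$, $\tau>0$, with a product of $N$ automorphisms.
\end{theorem}
\begin{proof}
Suppose that none of the marginals $\lambda_i$ on $X^f\times Y_i$ is a product.
Choose $\theta<1-1/N$ larger than $\theta_\gamma$, respectively larger than
$\gamma/(1+\gamma)$. For flows, Theorem~\ref{gap}, respectively
Theorem~\ref{hom}, contradicts Lemma~\ref{add}.

For automorphisms, consider the measures
\[
\widehat\lambda_i=\frac1\tau\int_0^\tau
\big((T^f_t\times Id)\lambda_i\big)\otimes\delta_t\,dt .
\]
Each is a non-product ergodic joining of $T^f$ with the suspension flow on
$Y_i\times[0,\tau)$, so its dimension is less than $\theta$. Hence there is a
sequence of $L$ along which, for almost every $t$ and all $i$, the set
$\{q_L\le2^{-\theta L}\}$ defined by $(T^f_t\times Id)\lambda_i$ has measure
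tending to zero. For such a $t$, the measure $(T^f_t\times Id)\lambda$
contradicts Lemma~\ref{add}.
\end{proof}

\begin{theorem}\label{disjoint}
For every singular roof $f$, the flow $T^f$ is disjoint from all flows of
probabilistic origin. Each automorphism $T^f_\tau$, $\tau>0$, is disjoint from
all Gauss--Poisson automorphisms.
\end{theorem}
\begin{proof}
By weak mixing, $T^f_\tau$ is ergodic. So the second assertion follows from
Lemma~\ref{divide} and Theorem~\ref{six}. Passing to time-one maps, we obtain
disjointness from Gauss--Poisson flows and their factors.

Now join $T^f$ with an ergodic stochastically continuous stationary ID process
$(\xi_t)$. For each $k$, the sequence $(\xi_t)_{t\in2^{-k}\Z}$ is ID and
ergodic, so it is independent of $X^f$ by Subsection~\ref{prob} and the second
assertion. The $\sigma$-algebras of these sequences increase to that of the
whole process.
\end{proof}

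\begin{lemma}\label{pair}
Let $f$ be homogeneous, and let $\lambda$ be an ergodic joining of two copies
$X_1,X_2$ of $T^f$ with $\mathcal S$. If each of $X_1,X_2$ is independent of
$Y$, then so is the pair $(X_1,X_2)$.
\end{lemma}
\begin{proof}
We have $\dim(\lambda|Y)\ge1$. By Theorem~\ref{hom}, $\lambda$ is therefore
invariant under a flow $\{\mathcal T_{sv}\}$ with $v\ne0$. If $v_1=v_2$, apply
\eqref{onesided} to the ergodic marginal on $X_1\times X_2$.

If $v_1\ne v_2$, this marginal is invariant under $\{T^f_s\times Id\}$, so it
is $\mu^f\otimes\mu^f$. When $v_1v_2\ne0$, it is ergodic for
$\{T^f_{sv_1}\times T^f_{sv_2}\}$ by weak mixing, and \eqref{onesided} applies
again. When, say, $v_2=0$, we see from \eqref{onesided} that $X_1$ is
independent of $(X_2,Y)$, which also suffices.
\end{proof}

The next proof uses a relative product in the way familiar from Ryzhikov's work
on pairwise independent joinings \cite{Ry}.

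\begin{theorem}\label{JP}
If $f$ is homogeneous, then $T^f$ is joining prime, and every pairwise
independent self-joining of $T^f$ is the product measure.
\end{theorem}
\begin{proof}
Let $\lambda$ be an ergodic joining of $T^f$ with a product of weakly mixing
flows on $Y_1$ and $Y_2$. By Theorem~\ref{six} we may assume that $X^f$ is
independent of $Y_2$. Form the relatively independent self-joining of $\lambda$
over $Y_1$, with coordinates $(z,y_2,y_1,z',y_2')$.

Both $(z,y_2,y_2')$ and $(z',y_2,y_2')$ have the ergodic law
$\mu^f\otimes\nu_2\otimes\nu_2$. Hence almost every ergodic component of the
law of $(z,z',y_2,y_2')$ satisfies the assumptions of Lemma~\ref{pair}, with
the same marginal on $Y=Y_2\times Y_2$. So $(z,z')$ is independent of
$(y_2,y_2')$.

Let $\varphi$ be a bounded real function on $X^f$, and put
$h(y_1,y_2)=\E(\varphi|y_1,y_2)$. Then
\[
\int h(y_1,y_2)h(y_1,y_2')\,d\nu_1(y_1)=\E\big(\varphi(z)\varphi(z')\,|\,y_2,y_2'\big)
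\]
is constant. Thus the integral operator $A:L^2(\nu_2)\to L^2(\nu_1)$ with
kernel $h$ satisfies $A^*A=0$, and so $A=0$, on functions of mean zero. This
means that $h$ does not depend on $y_2$. As $\varphi$ is arbitrary,
$\lambda=\lambda_{X^f,Y_1}\otimes\nu_2$.

The second assertion follows by induction on the number of copies
$X_0,\dots,X_n$, $n\ge2$. By weak mixing we may assume that the joining is
ergodic. By the inductive hypothesis any $n$ copies are independent. Apply the
JP property to $X_0$, with $Y_1=X_1\times\dots\times X_{n-1}$ and $Y_2=X_n$.
Either alternative gives the product measure.
\end{proof}

In particular, Theorem~\ref{JP} covers the Kochergin flows, whose roofs have a
power singularity of the same order on both sides, over every irrational
rotation.

\section{Flows on surfaces}
Let $\{\phi_t\}$ be a $C^\infty$ flow on a closed connected orientable surface,
preserving a smooth area form $dA$ of total mass one. Locally it is the
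Hamiltonian flow of a function $H$. A \emph{saddle} is a fixed point which is
not a local extremum of $H$.

\begin{definition}
The flow is \emph{of analytic type} if its set of fixed points is finite and
nonempty, and each saddle has a $C^\infty$ chart in which $H$ is real-analytic.
A saddle has \emph{degree} $k\ge2$ if in some such chart $H$ is, up to an
additive constant, a homogeneous polynomial of degree $k$.
\end{definition}

In genus at least two a fixed point always exists. By the Morse lemma, a
non-degenerate saddle has degree $2$.

A representation close to the following one is proved in \cite{KOZ}, also by
resolution of singularities. We give the argument because we need a closed
transversal and two-sided bounds on $f''$.

\begin{proposition}\label{repr}
Let $\{\phi_t\}$ be of analytic type. Apart from periodic orbits, the area has
finitely many ergodic components. Each is isomorphic to a special flow $T^f$ as
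in Subsection~\ref{setting}, with a singular roof. If all saddles have the same
degree $k$, the roof is homogeneous and $\gamma=1-2/k$.
\end{proposition}
\begin{proof}
Each saddle has finitely many separatrices. By the classical decomposition
theorem (\cite[Theorem~3.1.7]{Ni-Zh}, see also \cite{KOZ}), the surface is a
finite union of invariant domains of two kinds. Those of the first kind are
filled with periodic orbits. In those of the second kind every semi-orbit which
does not converge to a fixed point is dense.

In a domain of the second kind choose a smooth closed transversal. Parametrize
it by $\T$, proportionally to $|dH|$. Let $\Sigma$ be the set of its points
which never return. These are last intersections with incoming separatrices, so
$\Sigma$ is finite. It is nonempty, since otherwise the union of the orbits
meeting the transversal would be open, closed and free of fixed points.

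The return map $T$ is a rotation on each component of $\T\setminus\Sigma$, and
we extend it by right continuity. It has no periodic point whose orbit avoids
$\Sigma$. The flow on the domain is the special flow over $T$, with Lebesgue
measure, under the return time $f$. An IET has finitely many non-atomic ergodic
measures \cite{Kat}. So the ergodic components of Lebesgue measure are finitely
many, and they are its normalized restrictions to invariant sets.

It remains to study $f$. Orbits starting on one side of a point of $\Sigma$
cross a fixed finite nonempty sequence of sectors of saddles before they
return. Take such a sector $W$, normalize $H$ to vanish at the saddle, and let
$\chi\ge0$ be a smooth cut-off function equal to $1$ near the saddle. Let
$\tau(h)$ be the time integral of $\chi$ along $W\cap\{|H|=h\}$. Up to a linear
change of variable, $f(\sigma\pm h)$ is a finite sum of such functions and of a
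function smooth up to $h=0$.

We expand $\tau$ by the standard Mellin transform method (see \cite{AGV}). We
have
\[
\int_0^\infty h^s\tau(h)\,dh=\int_W|H|^s\chi\,dA .
\]
Use resolution of singularities and a partition of unity, and discard a part on
which $|H|$ is bounded below, which does not affect small $h$. The right side
becomes a finite sum of integrals
\[
\int_0^\infty\!\!\int_0^\infty(v^aw^b)^s\varphi(v,w)\,dv\,dw,
\]
with integers $a\ge1$, $b\ge0$ and smooth compactly supported $\varphi$.
Integration by parts shows that they extend meromorphically and decay rapidly
in vertical strips. Their poles have order at most two and form a discrete
subset of $(-\infty,0)$. By Mellin inversion and a shift of the contour,
\[
\tau(h)=\sum_\beta(c_\beta+c_\beta'\log h)h^{\beta-1}+\tau_0(h),
\]
where the sum is over finitely many $\beta>0$ and $\tau_0$ is $C^2$ up to
$h=0$.

Hence $f(\sigma\pm h)$ has an expansion of the same form. It tends to infinity
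as $h\to0$. So its leading term is a positive multiple of $|\log h|$, or of
$h^{-\gamma}|\log h|^\kappa$ with $0<\gamma<1$ and $\kappa\in\{0,1\}$.
Differentiating twice gives the condition of Definition~\ref{roof}.

Finally, let the saddle have degree $k$. The zero lines of $H$ are simple,
because the fixed point is isolated. In polar coordinates, the area of
$W\cap\{|H|<h\}$ is seen to be $\asymp h|\log h|$ for $k=2$ and
$\asymp h^{2/k}$ for $k\ge3$. This area is $\asymp\int_0^h\tau$. Hence the
leading term of $\tau$ is a positive multiple of $|\log h|$, respectively of
$h^{2/k-1}$.
\end{proof}

\begin{theorem}\label{main}
Let $\{\phi_t\}$ be an area-preserving flow of analytic type on a closed
connected orientable surface.
\begin{itemize}
\item[(i)] The flow, as well as each ergodic component of the area, is disjoint
from all flows of probabilistic origin.
\item[(ii)] No aperiodic ergodic component of the area has six independent
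nontrivial factors.
\item[(iii)] Suppose that all saddles have the same degree, for instance that
they are non-degenerate. Then every aperiodic ergodic component of the area is
joining prime. It has no two independent nontrivial factors, and all its
pairwise independent self-joinings are independent.
\end{itemize}
\end{theorem}
\begin{proof}
For aperiodic components, combine Proposition~\ref{repr} with
Theorems~\ref{six}, \ref{disjoint} and~\ref{JP}. For the statements on factors,
apply Theorem~\ref{six} to the joining carried by the graph of the factor map.
Periodic components are disjoint from flows of probabilistic origin, because
the latter are weakly mixing.

Finally, consider a joining of the whole flow with a flow $\mathcal S$ of
probabilistic origin. Almost every ergodic component of it joins $\mathcal S$
with an ergodic component of the area. So it is a product, and hence so is the
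original joining.
\end{proof}

\begin{remark}
The proof needs the singularities of the roof. It says nothing about flows on
the torus without fixed points, and it does not cover flat saddles. We do not
know whether (iii) holds for all flows of analytic type, or whether the fibres
in Theorem~\ref{gap} are always finite.
\end{remark}

\end{document}
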